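\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\cS}{\mathcal S}
\newcommand{\bb}{\mathrm b}
\newcommand{\defn}[1]{\textbf{\textit{#1}}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}
\title{\bf Here Comes the Seam Again\\ \normalsize\bf A c\`adl\`ag erasure of the Brownian sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a continuous process of Brownian spheres, one of each area, that grows through a single moving point. Each sphere is obtained from any later one by sewing shut a family of geodesic slits, and the two are locally isometric away from the seams. The process has no exceptional time at which it fails to be a topological sphere. It is the scaling limit of a face-by-face growth of uniform quadrangulations, and it exhausts the Brownian plane.
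\end{abstract}

\section{Introduction}

Uniform binary trees can be grown one leaf at a time \cite{LW}, and uniform quadrangulations one face at a time \cite{CS20,CS23}. For trees, growth also makes sense in the continuum: Brownian trees of all masses can be nested so as to grow through countably many points \cite{CFT}, or through a single one, in the manner of an SLE \cite{CCFT}. This paper does the same in dimension two, for the Brownian sphere \cite{LG13,Mie13}. A literal translation is impossible, since by invariance of domain a sphere cannot be embedded in another one without covering it. We will see that a Brownian sphere does contain a smaller one, once the latter has been slit open along geodesics. We begin with the discrete growth behind this statement.

A \defn{ranked binary tree} of size $n$ is a rooted plane binary tree with $n$ internal vertices, called \emph{nodes}, whose $n+1$ leaves carry the ranks $1,\dots,n+1$. Its \defn{best-of-three erasure}, due to Caraceni, Curien, Fleurat \& Twigt \cite{CCFT}, goes as follows. Walk up from the lowest node, always entering the subtree that holds at least two of the three smallest ranks above the current node, and stop at a node whose two children are leaves. Replace this cherry by a leaf bearing the smaller of its two ranks, and renumber the ranks in increasing order. By \cite[Proposition 1.1]{CCFT}, this turns a uniform ranked tree of size $n$ into a uniform one of size $n-1$. Give each node an independent uniform \emph{step} in $\{-1,0,1\}$, which it keeps until it is erased. Kolmogorov's extension theorem provides a sequence $(\boldsymbol T_n:n\geq0)$ of such trees, each being the erasure of the next.

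Now encode a binary tree by the Dyck word $w=\mathtt U\,w_{\rm left}\,\mathtt D\,w_{\rm right}$, where $w_{\rm left}$ and $w_{\rm right}$ encode its two subtrees and a leaf has the empty word. The word of $\boldsymbol T_n$ is the contour of a plane tree $R_n$, which has one edge for each node. Summing the steps from the root gives each vertex $v$ of $R_n$ a label $L(v)$. Add a base vertex $v_*$ and join each corner of $R_n$ to its \emph{successor}: this is the next corner in cyclic contour order whose label is smaller by one, or $v_*$ if there is none. By the Cori--Vauquelin--Schaeffer bijection \cite{Sch}, these arcs form a uniform pointed quadrangulation $Q_n$ with $n$ faces, rooted with the help of one fair coin. We write $d_n$ for its graph distance. To \defn{collapse} a face is to close it by identifying two opposite vertices and the two corresponding pairs of edges.

\begin{proposition}[Face by face, after \cite{CS20,CS23}]\label{prop:face}
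For $n\geq2$, the map $Q_{n-1}$ is obtained from $Q_n$ by collapsing one face. Moreover $d_{n-1}\leq d_n$ on the vertices of $R_{n-1}$.
\end{proposition}
\begin{proof}
A cherry contributes a factor $\mathtt{UD}$, so $R_{n-1}$ is $R_n$ minus a leaf $v$. Let $u$ be the parent of $v$, and let $s$ be the successor of the corner of $u$ that follows $v$. Consider the face of $Q_n$ containing the tree edge $uv$.
\begin{itemize}[nosep]
\item If $L(v)=L(u)+1$, it reads $v,u,s,u$. Identify $v$ with $s$.
\item If $L(v)=L(u)$, it reads $v,s,u,s$. Identify $v$ with $u$.
\item If $L(v)=L(u)-1$ and $s\neq v$, then $v$ and $s$ have the same successor $s'$ and the face reads $v,u,s,s'$. Identify $v$ with $s$.
\item If $s=v$, then $v$ is the only vertex of minimal label and the face reads $v_*,v,u,v$. Identify $v_*$ with $u$, and take $v$ as the new base vertex.
\end{itemize}
In each case the arcs of $Q_n$ become exactly the arcs from the corners of $R_{n-1}$ to their successors. This gives a graph homomorphism $Q_n\to Q_{n-1}$ which fixes the vertices of $R_{n-1}$.
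\end{proof}

Here is the continuous counterpart of a sequence of collapses. Let $X,Y$ be compact measured metric spaces and let $K\subset Y$ be a closed set of measure zero. A \defn{sewing of $X$ onto $Y$ along $K$} is a $1$-Lipschitz surjection $\pi:X\to Y$ which restricts to a measure-preserving, \emph{locally isometric} bijection from $\pi^{-1}(Y\setminus K)$ to $Y\setminus K$. The last requirement carries the content, since mere $1$-Lipschitz surjections between Brownian spheres can be obtained by rescaling. The Brownian sphere of area $t$ is the standard one, recalled in Section~\ref{sec:proof}, with distances multiplied by $t^{1/4}$ and masses by $t$.

\begin{theorem}[A c\`adl\`ag erasure of the Brownian sphere]\label{thm:main}
One can construct spaces $(\cS_t:t\in[0,1])$, where $\cS_t$ is a Brownian sphere of area $t$, maps $\pi_{t,s}:\cS_t\to\cS_s$ with $\pi_{s,r}\circ\pi_{t,s}=\pi_{t,r}$ for $r\leq s\leq t$, and a c\`adl\`ag curve $\xi:[0,1]\to\cS_1$, so that almost surely the following hold for all $0<s<t\leq1$ at once.
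\begin{enumerate}[label=(\roman*)]
\item \textsc{(Spheres)} The space $\cS_t$ is homeomorphic to $\mathbb S^2$, and it depends continuously on $t$ for the Gromov--Hausdorff--Prokhorov distance $d_{\rm GHP}$. The curve $\pi_{1,t}\circ\xi$ pushes the Lebesgue measure on $[0,t]$ forward to the area measure of $\cS_t$.
\item \textsc{(Nesting)} The map $\pi_{t,s}$ is a sewing along a set $K_{s,t}$. This set consists of the \defn{tip} $\xi_s=\pi_{1,s}(\xi(s))$ and of at most countably many geodesic segments, only finitely many of which leave any given neighborhood of the tip.
\item \textsc{(Growth through one point)} As $t\downarrow s$, the diameter of $\pi_{t,s}^{-1}(K_{s,t})$ tends to $0$.
\end{enumerate}
Moreover, giving mass $1/n$ to each vertex, we have for the metric $\sup_td_{\rm GHP}$
$$\left(\Big(\frac9{8n}\Big)^{1/4}\cdot Q_{\lfloor nt\rfloor}:t\in[0,1]\right)\xrightarrow[n\to\infty]{(d)}(\cS_t:t\in[0,1]).$$
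\end{theorem}

The spheres come with roots $\rho_t$, which the maps $\pi_{t,s}$ preserve. Letting the growth run forever produces the Brownian plane of Curien \& Le Gall \cite{CLG}.

\begin{theorem}[Growing up to the Brownian plane]\label{thm:plane}
The spaces $\cS_t$ and the maps $\pi_{t,s}$ extend to all $t\geq0$, into a self-similar process. Almost surely, for every $r>0$ there is a time $s$ such that, for all $t\geq s$, the map $\pi_{t,s}$ is an isometry between the balls of radius $r$ around the roots. The union $\mathcal P$ of these stabilized balls is a Brownian plane, and there are $1$-Lipschitz surjections $\pi_{\infty,t}:\mathcal P\to\cS_t$ with $\pi_{t,s}\circ\pi_{\infty,t}=\pi_{\infty,s}$.
\end{theorem}

In particular, rescaling $\cS_{\exp(r)}$ to unit area gives a continuous stationary process, indexed by $r\in\mathbb R$, whose marginal is the Brownian sphere.

\medskip
\textbf{Motivation}: Exact growth procedures are known for several families of planar maps \cite{AB,Bet,CS23}. They have served to bound mixing times \cite{CS20} and to transfer scaling limits at a fixed size \cite{Fle}. To our knowledge, no scaling limit was known for a monotone growth of maps \emph{as a process}, and no nested coupling of Brownian spheres had been found. The continuum dynamics of \cite{CFT,CCFT,CM} concern trees. Theorem~\ref{thm:plane} also upgrades the coupling of \cite{CLG}, which matches a small ball of one sphere with high probability, to an almost sure coupling of all spheres with one plane.

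The erasure of the underlying tree, including Lemma~\ref{lem:blocks} below, is taken from \cite{CCFT}. Two things remain to be understood on the sphere. First, its metric is an infimum over chains which may use the erased branches, so the effect of a cut is not obviously monotone or local. Proposition~\ref{prop:sewing} settles this with an explicit map. Second, the known structure theorems hold almost surely at one fixed time, whereas we need them at all times. The last step of the convergence proof is a sandwich argument in the spirit of \cite{Fle}. We do not know whether surfaces of higher genus can be grown in this way, nor whether a Brownian disk contains one of any prescribed smaller perimeter without slits.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first describe, deterministically, what happens to the space coded by a snake when branches of its tree are cut. We then apply this to the best-of-three erasure of the Brownian tree.

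\paragraph{Snakes and prunings}
A \defn{snake} of duration $t$ is a pair $(e,Z)$ of continuous functions on $[0,t]$, vanishing at $0$ and $t$, such that $e\geq0$ and $Z(u)=Z(v)$ whenever $d_e(u,v)=0$. Here $d_e(u,v)=e(u)+e(v)-2\min_{[u,v]}e$ for $u\leq v$. Let $p$ be the projection onto the real tree $[0,t]/\{d_e=0\}$, on which $Z$ is well defined, and let $\llbracket u,v\rrbracket$ be the path from $p(u)$ to $p(v)$. We glue $0$ to $t$, and $[u,v]$ now denotes the arc running forward from $u$ to $v$.

A \defn{pruning} is a closed set of times $A\ni0$ each of whose \emph{gaps} $(a,b)$, that is, components of the complement, satisfies $d_e(a,b)=0$. Let $c_A(u)$ be the last point of $A$ up to time $u$. The map $p\circ c_A$ is continuous. Hence for $u,v\in A$ the set $p(A\cap[u,v])$ is connected, and so contains $\llbracket u,v\rrbracket$. Put
$$m_A(u,v)=\min_{A\cap[u,v]}Z\qquad\text{and}\qquad z_A=\min_AZ.$$
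A \emph{link} of $A$ is an arc $[u,v]$ with endpoints in $A$, and its \emph{cost} is $Z(u)+Z(v)-2m_A(u,v)$. The smaller of the costs of $[u,v]$ and $[v,u]$ is a pseudo-metric $D_A^\circ(u,v)$. A \emph{chain} is a finite sequence of links, traversed in either direction, with free jumps between times of $A$ at $d_e$-distance zero. Let $D_A(u,v)$ be the infimal cost of a chain from $u$ to $v$. The space coded by $A$ is $S_A=A/\{D_A=0\}$, with the metric $D_A$ and the image of the Lebesgue measure on $A$.

For $c\in A$ and $z_A\leq h\leq Z(c)$, let $\Gamma_c^A(h)$ be the first time of $A$, from $c$ on, at which $Z=h$. We have
\begin{equation}\label{eq:geo}
D_A^\circ\big(\Gamma_c^A(h),\Gamma_{c'}^A(h')\big)\leq h+h'-2\min\big(h,h',m_A(c,c')\big).
\end{equation}
Indeed, the arcs $[c,\Gamma_c^A(h)]$, $[c,c']$ and $[c',\Gamma_{c'}^A(h')]$ have a connected union, and on its intersection with $A$ the function $Z$ is at least this minimum. As $D_A(u,v)\geq|Z(u)-Z(v)|$, each $\Gamma_c^A$ is a geodesic of $S_A$, a \emph{simple geodesic} in the terminology of \cite{LG13}.

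Sending an erased time $u$ to $c_A(u)$ would not be $1$-Lipschitz. We slide it down a geodesic instead:
$$g_A(u)=\min_{\llbracket c_A(u),u\rrbracket}Z,\qquad\pi_A(u)=\Gamma^A_{c_A(u)}\big(g_A(u)\vee z_A\big).$$
Note that $\pi_A(u)=u$ for $u\in A$. If $B\supset A$ is another pruning and $(a,b)$ is a gap of $A$ that meets $B$, its \defn{seam} is the geodesic segment $\{\Gamma_a^A(h):z_A\vee m_B(a,b)\leq h\leq Z(a)\}$. It contains $\pi_A(B\cap(a,b))$.

\begin{proposition}[Sewing]\label{prop:sewing}
Let $A\subset B$ be prunings of a snake.
\begin{enumerate}[label=(\alph*)]
\item The map $\pi_A$ induces a $1$-Lipschitz surjection $S_B\to S_A$. In particular $D_A\leq D_B$ on $A$. Moreover $\pi_A(\pi_B(u))=\pi_A(u)$ in $S_A$ for every time $u$.
\item Let $K\subset S_A$ be the closure of the union of the seams, and let $x\notin K$. Then $\pi_A$ maps the preimage of the open ball of radius $D_A(x,K)/3$ around $x$ isometrically onto that ball, and preserves the measure there.
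\item Suppose that $B\setminus A$ lies in an interval $J$ with endpoints in $A$, and that $Z$ oscillates by at most $\delta$ on $B\cap J$. Then the seams have length at most $\delta$, and on $A$ we have $D_B^\circ\leq D_A^\circ+2\delta$ and $D_B\leq D_A+4\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Let $[u,v]$ be a link of $B$, and set $M=m_B(u,v)$ and $H=(g_A(u)\wedge M)\vee z_A$. We claim that
\begin{equation}\label{eq:merge}
g_A(u)\wedge M=g_A(v)\wedge M\qquad\text{and}\qquad\Gamma^A_{c_A(u)}(H)=\Gamma^A_{c_A(v)}(H)\ \text{ in }S_A.
\end{equation}
If the link avoids $A$, then $c_A(u)=c_A(v)=c$. The paths $\llbracket c,u\rrbracket$ and $\llbracket c,v\rrbracket$ differ only within $\llbracket u,v\rrbracket$, where $Z\geq M$, and the claim follows. If the link meets $A$, it contains $c_A(v)$, and also the first point of $A$ from $u$ on, which codes the same point of the tree as $c_A(u)$. So $g_A(u)$, $g_A(v)$ and $m_A(c_A(u),c_A(v))$ are all at least $M$, and the claim follows from \eqref{eq:geo}.

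The distance from $\pi_A(u)$ to the common point in \eqref{eq:merge} is
$$(g_A(u)\vee z_A)-H\leq g_A(u)-g_A(u)\wedge M\leq Z(u)-M,$$
and likewise for $v$. Thus $D_A(\pi_A(u),\pi_A(v))$ is at most the cost of the link. Next consider a free jump, so that $p(u)=p(v)$. If this point belongs to $p(A)$, then $\pi_A(u)$ and $\pi_A(v)$ are times of $A$ that code it. Otherwise $u$ and $v$ lie in the same gap and $\pi_A(u)=\pi_A(v)$. Summing along chains shows that $\pi_A$ is $1$-Lipschitz. It is onto because it fixes $A$.

For the composition rule, let $c=c_B(u)$ and $h=g_B(u)\vee z_B$, and apply \eqref{eq:merge} to the link $[c,\pi_B(u)]$. There $M=h=Z(\pi_B(u))\geq g_A(\pi_B(u))$, so
$$\pi_A(\pi_B(u))=\Gamma^A_{c_A(c)}\big((g_A(c)\wedge h)\vee z_A\big)\quad\text{in }S_A.$$
The right side is $\pi_A(u)$, since $c_A(c)=c_A(u)$, $g_A(u)=g_A(c)\wedge g_B(u)$ and $z_B\leq z_A$.

(b) Call a link $[u,v]$ of $A$ \emph{bad} if $m_B(u,v)<M:=m_A(u,v)$. Other links have the same cost in $A$ and in $B$. A bad link contains a gap $(a,b)$ with $m_B(a,b)<M\leq Z(a)$, so that $\Gamma_a^A(M)\in K$. By \eqref{eq:geo}, this point is within $Z(u)-M$ of $u$ and within $Z(v)-M$ of $v$. Therefore a chain of $A$ that starts from $y$ and costs less than $D_A(y,K)$ has no bad link. With (a), this shows that $D_B(y,y')=D_A(y,y')$ whenever $D_A(y,y')<D_A(y,K)$, which is the case for any two points of the ball. Finally, the times of $B$ that are sent outside $K$ all belong to $A$. The isometry and the preservation of the measure follow.

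(c) Each gap of $A$ that meets $B$ lies in $J$ together with its endpoints. This gives the first two claims. For the third, let $[u,v]$ be a bad link and $M=m_A(u,v)$. Then $Z<M+\delta$ on $B\cap J$. If $w$ is the first point of the link in $J$, then $B\cap[u,w]\subset A$, so $D_B(u,w)\leq Z(u)-M+\delta$. In the same way, $v$ is within $Z(v)-M+\delta$ of $B\cap J$. The $D_B$-diameter of $B\cap J$ is at most $2\delta$. Given a chain of $A$, follow it up to its first bad link, go through $B\cap J$, and rejoin it at the end of its last bad link. The extra cost is at most $4\delta$.
\end{proof}

\paragraph{The Brownian snake}
From now on $e$ is a normalized Brownian excursion and, given $e$, the process $Z$ is centered Gaussian with $Z(0)=0$ and increments of variance $d_e(u,v)$. The Brownian sphere of area $1$ is $S_{[0,1]}$, rooted at the class of $0$. We use three known facts.
\begin{enumerate}[label=(F\arabic*)]
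\item Consider the contour function of $R_n$, its label function, and the distance $d_n$ as a function of two contour times. Divide times by $2n$, heights by $\sqrt{2n}$, and labels and distances by $(8n/9)^{1/4}$. This triple converges in law to $(e,Z,D_{[0,1]})$ for the uniform topology \cite{LG13}, \cite[Section 2.1]{Mie13}.
\item Almost surely, no time is a one-sided local minimum of both $e$ and $Z$ \cite[Lemma 3.2]{LP}, and the one-sided local minima of $e$ or $Z$ form a Lebesgue-null set. (Neither $0$ nor a typical time is such a minimum of $Z$, because $Z$ is a Brownian motion along branches.)
\item Almost surely, $D_{[0,1]}(u,v)=0$ if and only if $d_e(u,v)=0$ or $D^\circ_{[0,1]}(u,v)=0$. This is \cite[Theorem 3.4]{LG07} combined with (F2).
\end{enumerate}

We also need the way in which erasure proceeds in blocks. The \defn{key} of a node is the larger of the two minimal ranks found in its left and right subtrees. The nodes of key at most $\ell$ are those of the \defn{$\ell$-span}, the ranked binary tree induced by the leaves $1,\dots,\ell$.

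\begin{lemma}[{Blocks, \cite[Lemma 1]{CCFT}}]\label{lem:blocks}
Let $\bb_1,\dots,\bb_{\ell-1}$ be the nodes of the $\ell$-span of a ranked tree, in the order in which repeated erasure of the span removes them. Repeated erasure of the whole tree removes first $\bb_1$ and its descendants, then $\bb_2$ and its remaining descendants, and so on, and at last the remaining nodes.
\end{lemma}
\begin{proof}
Do not renumber the ranks, so that surviving nodes keep their keys. The smallest key in a subtree is its second smallest rank. Hence the walk always moves towards the strict descendant of smallest key. As long as a node of key at most $\ell$ lies strictly above it, the walk therefore moves as it would in the span. So it passes through the first surviving $\bb_i$.
\end{proof}

\paragraph{Construction of the limit process}
Let $U=(U_j:j\geq1)$ be i.i.d.\ uniform times, independent of the snake. Between any two of them, $e$ has a unique minimum, at a time $m$. To the branch point $\bb=p(m)$ we associate the component $I(\bb)$ of $\{e\geq e(m)\}$ that contains $m$. The local minima of $e$ are distinct, so $e>e(m)$ in the interior of $I(\bb)$ except at $m$. On both sides of $I(\bb)$, and arbitrarily close to it, $e$ takes values below $e(m)$.

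The times $U_1,\dots,U_\ell$ span a ranked binary tree. Let $\bb_1,\dots,\bb_{\ell-1}$ be its nodes in order of erasure, and let $\bb_\ell$ be the root, with $I(\bb_\ell)=[0,1]$. Set $A_0^\ell=[0,1]$, $t_0=1$ and, for $1\leq i\leq\ell$,
$$A_i^\ell=[0,1]\setminus\bigcup_{j\leq i}\operatorname{int}I(\bb_j),\qquad t_i=\operatorname{Leb}(A_i^\ell),\qquad P_i=A_{i-1}^\ell\cap I(\bb_i).$$
Then $1=t_0>\dots>t_\ell=0$. For $i<\ell$, the set $A_i^\ell$ is a finite union of non-degenerate intervals. We call $[t_i,t_{i-1}]$ a \emph{block} of level $\ell$, and $P_i$ its \emph{piece}.

Each piece is a union of at most three intervals, contains at most two of $U_1,\dots,U_\ell$, and has a connected image in the tree. Let $\delta_\ell$ be the largest of the Lebesgue measures, $d_e$-diameters and $Z$-oscillations of the pieces of level $\ell$. Since the $U_j$ are dense, $\delta_\ell\to0$ almost surely.

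By Lemma~\ref{lem:blocks}, each $A_i^\ell$ reappears at all higher levels, and the intervals $I(\bb)$ attached to the sub-blocks of a block lie within the interval of that block. We may thus define $A_t$ as the intersection of all the $A_i^\ell$ of measure at least $t$. These sets increase with $t$, and $\operatorname{Leb}(A_t)=t$. They are prunings, because each gap is an increasing union of intervals $\operatorname{int}I(\bb)$. We abbreviate $c_{A_t}$, $D_{A_t}$, $D^\circ_{A_t}$ by $c_t$, $D_t$, $D_t^\circ$, and define
$$\cS_t=S_{A_t},\qquad\pi_{t,s}=\text{the map }\cS_t\to\cS_s\text{ induced by }\pi_{A_s},\qquad\phi_t(u)=\operatorname{Leb}(A_t\cap[0,u]).$$
We extend $D_t$ continuously to $[0,1]^2$ by composing it with $c_t$.

If $t_i\leq s\leq t\leq t_{i-1}$, then
\begin{equation}\label{eq:block}
A_t\setminus A_s\subset I(\bb_i)\qquad\text{and}\qquad A_t\cap I(\bb_i)\subset P_i.
\end{equation}
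So Proposition~\ref{prop:sewing}(c) applies with $J=I(\bb_i)$ and $\delta=\delta_\ell$. The times $c_s(u)$ and $c_t(u)$ are either equal or both in $A_t\cap J$, a set of $D^\circ_t$-diameter at most $2\delta_\ell$. Hence
\begin{equation}\label{eq:cont}
\|e\circ c_t-e\circ c_s\|_\infty\leq\delta_\ell,\qquad\|Z\circ c_t-Z\circ c_s\|_\infty\leq\delta_\ell,\qquad\|D_t-D_s\|_\infty\leq8\delta_\ell.
\end{equation}
In particular, these three functions depend continuously on $t$ for the uniform norm.

\begin{lemma}[No exceptional time for (F2)]\label{lem:snake}
Almost surely, for every $t\in(0,1]$, there is a snake $(e^t,Z^t)$ of duration $t$ such that $(e^t,Z^t)\circ\phi_t=(e,Z)\circ c_t$. It codes $\cS_t$ and satisfies the conclusions of {\rm(F2)}.
\end{lemma}
\begin{proof}
For large $\ell$, take $i<\ell$ with $t_i<t\leq t_{i-1}$, and let $J=I(\bb_i)$. Outside $J$, the set $A_t$ coincides with $A_i^\ell$. If $u<v$ are in $A_t$ and $\phi_t(u)=\phi_t(v)$, then $[u,v]$ lies in the closure of a gap of $A_i^\ell$. So either $u$ and $v$ are the endpoints of that gap, or both are in $P_i$. Thus $d_e(u,v)\leq\delta_\ell$ for all large $\ell$, and $p(u)=p(v)$. This defines $(e^t,Z^t)$. The time change $\phi_t$ preserves $d_e$, the costs of links and the measure, so the new snake codes $\cS_t$.

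As $\ell\to\infty$, the intervals $\phi_t(J)$ decrease to a point $\theta$. Immediately on both sides of $\phi_t(J)$, the function $e^t$ takes values below its minimum over $\phi_t(J)$. So $\theta$ is not a one-sided local minimum of $e^t$. Any other time lies outside $\phi_t(J)$ for large $\ell$. If it is the image of one of the finitely many gaps of $A_i^\ell$, it is not a one-sided local minimum of $e^t$, for the same reason. Otherwise $(e^t,Z^t)$ is a translate of $(e,Z)$ in a neighborhood of this time, and (F2) applies.
\end{proof}

We now identify the law of $(e^t,Z^t)$. In the next lemma, $R_k$, $Q_k$ and $d_k$ refer, for $k\leq n$, to the successive erasures of $\boldsymbol T_n$. Let $x_k(u)$ be the last ancestor in $R_k$ of the vertex of $R_n$ visited at time $\lfloor2nu\rfloor$, and put
$$D_t^n(u,v)=(9/8n)^{1/4}\,d_k\big(x_k(u),x_k(v)\big),\qquad k=\lfloor nt\rfloor.$$

\begin{lemma}[Convergence at a fixed time]\label{lem:fixed}
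For each $t\in(0,1]$, the pair $(e^t,Z^t)$ is a Brownian snake of duration $t$. The trees $\boldsymbol T_n$ can be coupled with $(e,Z,U)$ so that $\|D_t^n-D_t\|_\infty\to0$ in probability for each $t$.
\end{lemma}
\begin{proof}
Let $e^n,Z^n$ be the contour and label functions of $R_n$, rescaled as in (F1). Each leaf of $\boldsymbol T_n$ has a position in the Dyck word. Let $U_j^n\in[0,1]$ be the rescaled position of the leaf of rank $j$. The $j$-th leaf from the left is preceded by exactly $j-1$ letters $\mathtt D$, and heights are $o(n)$, so the leaves are asymptotically equidistributed. The ranks are uniform and independent of $(e^n,Z^n)$. By Skorokhod's theorem we may therefore assume that $(e^n,Z^n,U^n)\to(e,Z,U)$ almost surely.

Take two leaves at positions $x<y$ and let $h=\min_{[x,y]}e^n$. The factor coding the subtree of their last common ancestor starts at the last visit of $e^n$ to $h$ before $x$. It ends when $e^n$ first drops below $h$ after $y$, or at time $1$. By the properties of $I(\bb)$ noted above, this factor converges to the corresponding interval $I(\bb)$. For fixed $\ell$ and large $n$, the $\ell$-spans also have the same shape, since the minima of $e$ between consecutive marks are distinct.

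Let $A_t^n$ be the closed set occupied by the letters still present at size $\lfloor nt\rfloor$, together with $0$, and define $c_t^n,\phi_t^n$ from it as above. By Lemma~\ref{lem:blocks}, the set occupied just after $\bb_i$ is erased is a finite union of intervals, whose endpoints converge to those of $A_i^\ell$. If $t_{i+1}<t<t_{i-1}$, then for large $n$ the set $A_t^n$ is squeezed between these discrete versions of $A_{i+1}^\ell$ and $A_{i-1}^\ell$. As in \eqref{eq:cont}, replacing $A^n_t$ by either of them changes $\phi_t^n$, $e^n\circ c_t^n$ and $Z^n\circ c_t^n$ by at most $2\delta_\ell+o(1)$. Letting $n\to\infty$ and then $\ell\to\infty$ gives, almost surely and uniformly on $[0,1]$,
\begin{equation}\label{eq:conv}
\phi_t^n\to\phi_t\qquad\text{and}\qquad(e^n,Z^n)\circ c_t^n\to(e,Z)\circ c_t.
\end{equation}
The pair $(e^n,Z^n)\circ c_t^n$ consists of the rescaled contour and label functions of $R_{\lfloor nt\rfloor}$, composed with $\phi_t^n$. These functions therefore converge almost surely to $(e^t,Z^t)$, and (F1) identifies its law.

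Finally, if $X_n\to X$ almost surely and $(X_n,Y_n)\to(X,F(X))$ in law with $F$ measurable, then $Y_n\to F(X)$ in probability. By (F1), the rescaled distances in $Q_{\lfloor nt\rfloor}$ thus converge in probability to the pseudo-metric coded by $(e^t,Z^t)$. It remains to compose with $\phi_t^n$.
\end{proof}

\begin{proposition}[No exceptional time for the topology]\label{prop:sphere}
Almost surely, for every $t\in(0,1]$, the snake $(e^t,Z^t)$ satisfies the conclusion of {\rm(F3)}, and $\cS_t$ is homeomorphic to $\mathbb S^2$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:fixed}, (F3) holds almost surely at all rational times. Fix any $t$. On the circle $\phi_t(A_t)$, consider the two equivalence relations $\{d_e=0\}$ and $\{D_t^\circ=0\}$. A time with a non-trivial class for the first is a one-sided local minimum of $e^t$, and for the second, of $Z^t$. By Lemma~\ref{lem:snake} no time is both, so the union of the two relations is an equivalence relation.

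Let $u,v\in A_t$ satisfy $D_t(u,v)=0$. For each $\ell$, pick a rational $s\in(0,t)$ in a common block with $t$, and set $u_\ell=\pi_{A_s}(u)$ and $v_\ell=\pi_{A_s}(v)$. By Proposition~\ref{prop:sewing}(a), we have $D_s(u_\ell,v_\ell)=0$. So (F3) at time $s$ and Proposition~\ref{prop:sewing}(c) give
$$d_e(u_\ell,v_\ell)=0\qquad\text{or}\qquad D_t^\circ(u_\ell,v_\ell)\leq2\delta_\ell.$$
Moreover $D_t^\circ(u,c_s(u))\leq2\delta_\ell$ and $D_s^\circ(c_s(u),u_\ell)\leq\delta_\ell$, whence $D_t^\circ(u,u_\ell)\leq5\delta_\ell$. The same holds for $v$. Along a subsequence, $(u_\ell,v_\ell)$ converges to some $(u',v')$ in $A_t^2$. Each of the pairs $(u,u')$, $(u',v')$ and $(v',v)$ belongs to one of the two relations, hence so does $(u,v)$. This is (F3) at time $t$.

For the topology we use Moore's theorem, as in \cite{LP}. Local minima of $Z^t$ might fail to be distinct at some times, so we give a version of the argument that does not need this, following the picture in \cite{DMS}. For a positive continuous function $f$ on the circle, let $\Delta_f=\{r\leq f(\theta)\}$ in polar coordinates. This is a closed topological disk. Partition it into \emph{cells}: the central disk $\{r\leq\min f\}$, and the components of $\Delta_f\cap\{r=h\}$ for $h>\min f$, which are points or arcs. The cells are the fibers of a continuous map from $\Delta_f$ onto the real tree coded by $f$, which sends $(r,\theta)$ to the ancestor of $\theta$ at height $r\vee\min f$. Every cell meets the boundary. A cell which is not a point meets it only at one-sided local minima of $f$.

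Take for $f$ the functions $e^t$ and $Z^t$, shifted to be positive, and glue the two disks along their boundaries. Both trees map continuously onto $\cS_t$, so we obtain a continuous surjection $\mathbb S^2\to\cS_t$. By Lemma~\ref{lem:snake}, a non-trivial cell of one disk never meets a non-trivial cell of the other. By (F3) at time $t$, each fiber is therefore a single cell: a point, an arc or a closed disk. Such a set is connected and has connected complement. As $\cS_t$ is not a point, Moore's theorem \cite{Moore} shows that it is homeomorphic to $\mathbb S^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The law of $\cS_t$ is given by Lemma~\ref{lem:fixed}, the composition rule by Proposition~\ref{prop:sewing}(a), and the topology by Proposition~\ref{prop:sphere}. Continuity for $d_{\rm GHP}$ follows from \eqref{eq:cont} and $\operatorname{Leb}(A_t\setminus A_s)=t-s$.

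\emph{The curve.} For $s\in[0,1)$ and each $\ell$, take $i$ with $t_i\leq s<t_{i-1}$ and let $J_\ell=I(\bb_i)$. These intervals decrease with $\ell$, and their left endpoints belong to $A_s$. Let $u(s)\in A_s$ be the limit of these endpoints. Let $\xi(s)$ be its class in $\cS_1$, so that $\xi_s$ is its class in $\cS_s$. On $[t_i,t_{i-1})$ we have $u(s)\in P_i$. The pieces have vanishing diameter in the tree, which maps continuously onto $\cS_1$. Hence $\xi$ is c\`adl\`ag, and we set $\xi(1)=\xi(1-)$. Since $[0,t]\cap[t_i,t_{i-1}]$ and $A_t\cap P_i$ have the same measure for all $i$, letting $\ell\to\infty$ shows that $p\circ u$ on $[0,t]$ and $p$ on $A_t$ have the same image measure. This completes (i).

\emph{The seams.} Let $K_{s,t}$ be the set $K$ of Proposition~\ref{prop:sewing}(b) for $A_s\subset A_t$. For each $\ell$, all but finitely many gaps of $A_s$ lie in $J_\ell$, and at least one of those in $J_\ell$ meets $A_t$. Their seams start in $A_s\cap J_\ell$, hence within $2\delta_\ell$ of $\xi_s$. By uniform continuity of $Z$, only finitely many seams are longer than any given $\varepsilon>0$. So $K_{s,t}$ has the announced form.

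To see that it has measure zero, consider a time which is a one-sided local minimum of neither $e^s$ nor $Z^s$. Almost every time is of this kind, by Lemma~\ref{lem:snake}. Such a time is alone in its class, by Proposition~\ref{prop:sphere}. It is not of the form $\phi_s(\Gamma^{A_s}_a(h))$ with $h<Z(a)$, since the latter is a one-sided local minimum of $Z^s$. So it can be mapped into $K_{s,t}$ only if it codes the tip or the starting point of a seam, and this concerns countably many times. With Proposition~\ref{prop:sewing}(a) and (b), this proves (ii).

If $t\leq t_{i-1}$, all the seams start in $A_s\cap J_\ell$ and have length at most $\delta_\ell$, so $K_{s,t}$ has diameter at most $4\delta_\ell$. For $v\in A_t$ we have $D_s(c_s(v),\pi_{A_s}(v))\leq\delta_\ell$. By \eqref{eq:cont}, the map $\pi_{t,s}$ thus shortens no distance by more than $10\delta_\ell$. So $\pi_{t,s}^{-1}(K_{s,t})$ has diameter at most $14\delta_\ell$, which proves (iii).

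\emph{The scaling limit.} We work in the coupling of Lemma~\ref{lem:fixed}. Let $k\leq k'\leq k''$ and $\omega=\max_u|L(x_{k''}(u))-L(x_k(u))|$. The vertices $x_k(u)$, $x_{k'}(u)$ and $x_{k''}(u)$ are visited during one stretch of the contour of $R_{k''}$, along which labels stay within $\omega$ of $L(x_k(u))$. Following successors until they merge, as in \cite[Lemma 3.1]{LG07}, shows that their $d_{k''}$-distances are at most $4\omega+2$. By Proposition~\ref{prop:face}, the same bound holds for $d_{k'}(x_k(u),x_{k'}(u))$, and $d_k\leq d_{k'}\leq d_{k''}$ wherever these are defined. Hence for $s\leq r\leq t$,
$$D_s^n-\eta\leq D_r^n\leq D_t^n+\eta,\qquad\text{where}\quad\eta=8\,\|Z^n\circ c_t^n-Z^n\circ c_s^n\|_\infty+4(9/8n)^{1/4}.$$
Apply this to consecutive multiples $s,t$ of $1/N$. Let $n\to\infty$ using Lemma~\ref{lem:fixed} and \eqref{eq:conv}, then let $N\to\infty$ using \eqref{eq:cont}. We obtain
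$$\sup_{r\in[0,1]}\|D_r^n-D_r\|_\infty\to0\quad\text{in probability}.$$
For the measures, place the mass of each non-root vertex of $R_{\lfloor nt\rfloor}$ at the end of its letter $\mathtt U$. The distribution function of the resulting measure on $[0,1]$ is $\phi_t^n+o(1)$, since heights are $o(n)$. It converges to $\phi_t$, uniformly in $t$ by monotonicity. The functions $D_t$ are equicontinuous, and the base vertex is adjacent to a tree vertex. The convergence for $\sup_td_{\rm GHP}$ follows.
\end{proof}

\section{Proof of Theorem \ref{thm:plane}}

We first check that the marked snake $(e,Z,U)$ reproduces itself under erasure. For $j\geq2$, let $\tau_j$ be the birth time of the branch point of key $j$, that is, $\tau_j=t_i$ if this point is $\bb_i$. Set $\tau_1=0$. Choose a deterministic $\lambda\in(0,1)$ which is almost surely none of the $\tau_j$. Let $U'$ be the subsequence of $(\phi_\lambda(U_j):j\geq1)$ formed by the indices with $\tau_j<\lambda$. It is infinite, because the birth times are dense.

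In the discrete erasure, a rank disappears exactly when the node having that key does. So in the coupling of Lemma~\ref{lem:fixed}, the positions of the leaves of ranks $1,2,\dots$ at size $\lfloor\lambda n\rfloor$ converge to $U'$. That tree is uniform, hence $(e^\lambda,Z^\lambda,U')$ is a rescaled copy of $(e,Z,U)$. Erasure does not change the order of the keys, so the prunings built from this copy are the sets $\phi_\lambda(A_t)$ for $t\leq\lambda$.

By Kolmogorov's theorem, there is a sequence of marked Brownian snakes of durations $T_j=\lambda^{-j}$, each being the erasure of the next. This defines $\cS_t$ and $\pi_{t,s}$ at all times. On $[0,T_j]$, the process is the scaling limit of $(Q_{\lfloor nt\rfloor})$ by Theorem~\ref{thm:main}. Replacing $n$ by a multiple of $n$ shows that it is self-similar.

Let $\bb^{(j)}$ be the branch point between the first two marks at time $T_j$, and put
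$$g(u)=\min_{\llbracket0,u\rrbracket}Z,\qquad r_j=-g(\bb^{(j)}).$$
The variable $r_j$ has the law of $T_j^{1/4}r_0$, and $r_0>0$ almost surely. So $\limsup r_j=\infty$ almost surely.

All growth after time $T_j$ takes place above $\bb^{(j)}$. Indeed, let $\ell$ be the key of $\bb^{(j)}$ in one of the later snakes. It is the smallest key still present at time $T_j$, so $\bb^{(j)}$ is the last node of the $\ell$-span to be erased, which is its lowest node. Thus $A_{T_j}$ contains $A_{\ell-1}^\ell$, the complement of $\operatorname{int}I(\bb^{(j)})$. Consequently, for every $t>T_j$, all the seams of $K_{T_j,t}$ start from points where $g\leq-r_j$.

Now apply the first identity of \eqref{eq:merge} to the pruning $\{0\}$. It shows that $g$ is $1$-Lipschitz on $\cS_{T_j}$, which is a form of the cactus bound of \cite{CLM}. It also shows that $g(\Gamma_c(h))=g(c)\wedge h$ along simple geodesics. Hence $g\leq-r_j$ on the whole of $K_{T_j,t}$, and this set is at distance at least $r_j$ from the root. By Proposition~\ref{prop:sewing}(a) and (b), the map $\pi_{t,T_j}$ is an isometry between the open balls of radius $r_j/3$ around the roots, for all $t\geq T_j$.

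So the balls stabilize, and $(\cS_t,\rho_t)$ converges almost surely to their union $\mathcal P$ in the local Gromov--Hausdorff sense. By \cite[Theorem 1]{CLG}, Brownian spheres of diverging area converge in law to the Brownian plane in this sense, which identifies $\mathcal P$. On the ball of radius $r_j/3$ with $T_j\geq t$, define $\pi_{\infty,t}=\pi_{T_j,t}$. By the composition rule, these definitions agree and give compatible $1$-Lipschitz maps.

It remains to see that $\pi_{\infty,t}$ is onto. Choose $j$ with $T_j\geq t$ and $r_j>-\min Z^t$. A time $u\in A_t$ then lies outside $I(\bb^{(j)})$. It is joined to $0$ by a link avoiding this interval, whose cost no longer changes after time $T_j$. The class of $u$ thus stays at bounded distance from the root in all later spheres. It defines a point of $\mathcal P$, which $\pi_{\infty,t}$ maps to the class of $u$ in $\cS_t$. \qed

\end{document}
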